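# Soliton resolution without symmetry for the focusing cubic wave equation in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove soliton resolution, with no assumption of symmetry, smallness or boundedness, for the conformal cubic wave equation on hyperbolic 3-space. We deduce that solutions of $\partial_t^2u-\Delta u=u^3$ in $\mathbb R^{1+3}$ decompose into Lorentz-boosted self-similar solutions and radiation. This holds at every blow-up point, and as $t\to\infty$ for global solutions with data in a weighted energy space. At a non-characteristic blow-up point the rescaled solution converges to a unique profile. Global solutions in the weighted class scatter in the energy space. In the critical space they either scatter or grow at least like $\sqrt{\log t}$, which is sharp. Arbitrarily many solitons can occur.

## 1. Introduction

We study real solutions of
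$$\Box u:=\partial_t^2u-\Delta u=u^3,\qquad x\in\mathbb R^3. \tag{1.1}$$
Write $\vec u=(u,\partial_tu)$ and $\mathcal H^\nu=\dot H^\nu\times\dot H^{\nu-1}$. The critical space is $\mathcal H^{1/2}$. Let $B$ be the unit ball of $\mathbb R^3$.

### Previous results

*Global solutions.* Numerics of Bizoń and Zenginoğlu [BZ] suggest that solutions at the threshold of blow-up are asymptotically self-similar. Donninger and Zenginoğlu [DZ] proved conditional stability of the solution $\sqrt2/t$. Dodson and Lawrie [DL] proved that radial solutions bounded in $\mathcal H^{1/2}$ scatter. Duyckaerts and Negro [DN] found explicit global solutions asymptotic to $\pm\sqrt2/t$, with critical norm of size $\sqrt{\log t}$. For data in $\mathcal H^{1/2}\cap\mathcal H^1$ they conjectured that:

- every global non-scattering solution is asymptotic to a self-similar solution (Conjecture 1);
- every global solution is bounded in $\mathcal H^\nu$ for $\frac12<\nu\le1$ (Conjecture 3);
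- for some $\beta>0$, a bound $O((\log t)^\beta)$ on the critical norm implies scattering (Conjecture 4).

*Blow-up.* Merle and Zaag [MZ1, MZ2] determined the blow-up rate at non-characteristic points; see also [KSV]. The asymptotic behaviour is known in one dimension, for radial solutions away from the origin, and in perturbative regimes; see [DS] and the survey [Z]. The difficulty specific to (1.1) is that the Lyapunov functional dissipates only on the boundary of the light cone.

*Soliton resolution.* For bounded solutions of the energy-critical wave equation, resolution is known in the radial case (see [DKM, JL]). Without symmetry it is known along one sequence of times [DJKM], and for all times under restrictions on the solitons. Even for one soliton the profile can depend on the sequence of times; see [CHS] and its references.

### Results

Let $\mathbb H=\{X=(X_0,X'):X_0^2-|X'|^2=1,\ X_0>0\}$ be hyperbolic 3-space, with isometry group $G=O^+(1,3)$. Put $o=(1,0)$, $r=d(o,X)$ and $A=-\Delta_{\mathbb H}-1$. In the cone $|x|<t$, the substitution
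$$v(\tau,X)=e^\tau u(e^\tau X) \tag{1.2}$$
turns (1.1) into
$$v_{\tau\tau}+Av=v^3. \tag{1.3}$$
Let $H$ be the completion of $C_c^\infty(\mathbb H)$ for $\|f\|_H^2=\int|\nabla f|^2-f^2$, and let $\mathcal E=H\times L^2$. The conserved energy is $E=\frac12\|\vec v\|_{\mathcal E}^2-\frac14\int v^4$. The solitons are the elements of
$$\Sigma=\{Q\in H\setminus\{0\}:AQ=Q^3\}.$$
Write $Q(X)=X_0^{-1}\phi(X'/X_0)$, and call $\phi$ the *profile* of $Q$. Then $Q$ corresponds to the self-similar solution $q=t^{-1}\phi(x/t)$, and $Q\circ g^{-1}$ to a Lorentz transform of $q$. There are infinitely many profiles, even radial ones [BBMW].

**Theorem 1 (soliton resolution).** *Let $\vec v\in C([0,\infty);\mathcal E)$ solve (1.3).*

*(a) If $\|\vec v(0)\|_{\mathcal E}\le M$, then $\sup_\tau\|\vec v(\tau)\|_{\mathcal E}\le C(M)$.*

*(b) There is a finite-energy solution $v_L$ of $(\partial_\tau^2+A)v_L=0$ such that every sequence $\tau_n\to\infty$ has a subsequence along which*
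$$\vec v(\tau_n)=\vec v_L(\tau_n)+\sum_{j=1}^J(Q_j\circ g_{j,n}^{-1},0)+o_{\mathcal E}(1). \tag{1.4}$$
*Here $Q_j\in\Sigma$, $g_{j,n}\in G$, $d(g_{i,n}o,g_{j,n}o)\to\infty$ for $i\ne j$, and $r(g_{j,n}o)/\tau_n\to0$. Moreover $E=\frac12\|\vec v_L\|_{\mathcal E}^2+\frac14\sum_j\int Q_j^4$.*

*(c) If $v$ is radial, then $\vec v(\tau)-\vec v_L(\tau)\to(Q,0)$ for a single $Q\in\Sigma\cup\{0\}$.*

By the energy identity, either $J=0$ for all sequences or $J\ge1$ for all sequences.

A blow-up solution of (1.1) with data in $H^1\times L^2$ has a maximal domain $\{0\le t<T(x)\}$, with $T$ 1-Lipschitz. A point $x_0$ is *non-characteristic* if $T(x)\ge T(x_0)-\delta|x-x_0|$ for some $\delta<1$ and all $x$. The map
$$\Psi(\tau,X)=\Omega\cdot(\sinh\tau,X'),\qquad\Omega=(\cosh\tau+\cosh r)^{-1},$$
sends $\mathbb R\times\mathbb H$ conformally onto the diamond $\Diamond=\{|t|+|x|<1\}$.

**Theorem 2 (blow-up).** *Let $u$ be any such blow-up solution.*

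*(a) Take any $x_0$, and normalize so that $(T(x_0),x_0)=(1,0)$. Then Theorem 1 applies to $v=\Omega\,u\circ\Psi$, and $J\ge1$.*

*(b) The blow-up surface contains no null segment: $|T(x)-T(x')|<|x-x'|$ for $x\ne x'$.*

*(c) If $x_0$ is non-characteristic, there is a profile $\phi\neq0$ such that, as $\lambda\downarrow0$,*
$$(\lambda u,\lambda^2\partial_tu)(T(x_0)-\lambda,x_0+\lambda y)\to(\phi,\phi+y\cdot\nabla\phi)\quad\text{in }H^1(B)\times L^2(B).$$

**Theorem 3 (global solutions).** *Let $\vec u\in C([t_0,\infty);\mathcal H^{1/2}\cap\mathcal H^1)$, $t_0\ge0$, solve (1.1), with*
$$\int(1+|x|)\,|\nabla_{t,x}u(t_0,x)|^2dx<\infty. \tag{1.5}$$

*(a) Theorem 1 applies to the function (1.2) on some interval $[\tau_0,\infty)$.*

*(b) There is a solution of $\Box u_L=0$ with $\vec u_L(0)\in\mathcal H^\nu$ and $\|\vec u(t)-\vec u_L(t)\|_{\mathcal H^\nu}\to0$ for all $\nu\in(\frac12,1]$.*

*(c) If $J=0$, then $u$ scatters in $\mathcal H^{1/2}$. If $J\ge1$, then $\vec u_L(0)\notin\mathcal H^{1/2}$ and*
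$$\liminf_{t\to\infty}\|\vec u(t)\|_{\mathcal H^{1/2}}/\sqrt{\log t}>0.$$

*(d) If $u$ is radial, then $\|u(t)-t^{-1}\phi(x/t)1_{|x|<t}\|_{L^3(\mathbb R^3)}\to0$, where $\phi$ is the profile of the limit in Theorem 1(c).*

**Theorem 4 (multi-solitons).** *For each $k\ge1$, the case $J\ge2k$ occurs in both Theorems 2 and 3 with $C_c^\infty$ data. The global examples satisfy $\lambda u(\lambda\,\cdot)\to0$ in $L^4_{loc}(\{|x|<t\})$ as $\lambda\to\infty$, while*
$$\limsup_{t\to\infty}\|\partial_tu(t)\|_{L^{3/2}(|x|<t-t^{3/4})}=\infty.$$

Conjecture 1 of [DN] asks that $\vec u$ approach one self-similar solution in $L^3\times L^{3/2}(|x|<t-\sqrt t)$. Theorem 4 disproves it, and Theorem 3(a) is the corrected statement. For global solutions satisfying (1.5), Theorem 3 proves Conjecture 3, and proves Conjecture 4 for every $\beta<\frac12$. This range is optimal by the examples of [DN].

The results have the following limits. The weighted term in (1.5) has the scaling of $\mathcal H^{1/2}$, and (1.5) holds for the examples of [DN], but we do not treat all of $\mathcal H^{1/2}\cap\mathcal H^1$. We do not claim that $J$ and the $Q_j$ in (1.4) are independent of the subsequence. We do not address the stable manifold conjecture of [DN].

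### Method

The main step is to show that a solution of (1.3) which radiates in neither time direction is stationary. We transport the difference of two of its time translates to $\Diamond$. Because there is no radiation, its extension by zero is a compactly supported solution of a linear wave equation on $\mathbb R^{1+3}$. A Carleman estimate of Kenig–Ruiz–Sogge type [KRS, JKL] forces it to vanish.

The reduction to nonradiative solutions follows the strategy of [DKM]. The double Duhamel argument in Section 5 is inspired by Tao [Tao], and Section 3 adapts an argument of Cazenave [C] to an energy with no mass term. For the use of (1.2) in this subject, see [Tat, SS].

## 2. Preliminaries

Unless indicated, $\|\cdot\|_p$ and $\int$ refer to $\mathbb H$, and $\langle\cdot,\cdot\rangle$ is the inner product of $\mathcal E$.

### 2.1. The energy space

We use the Sobolev inequality $\|f\|_p\lesssim\|f\|_H$ for $2<p\le6$; see [SS, §2]. It implies that (1.3) is locally well posed in $\mathcal E$, with lifespan bounded below in terms of the norm. It also gives $\|Q\|_H^2=\int Q^4\ge c_0>0$ on $\Sigma$.

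The function $b=\log(X_0-X_1)$ satisfies $|\nabla b|=1$ and $\Delta b=2$. Hence
$$\|f\|_H=\|\nabla f+f\nabla b\|_2. \tag{2.1}$$

**Lemma 2.1.** *If $\|f\|_H\le M$, $Y\subset\mathbb H$ is measurable and $\lambda>0$, then*
$$\int_Yf^4\le C_M\lambda+C_{M,\lambda}\sup_X\|f\|^2_{L^4(Y\cap B_1(X))}.$$

*Proof.* We have $\int\min(|f|,\lambda)^4\le\lambda\|f\|_3^3$. By (2.1), $a=(|f|-\lambda)_+$ satisfies $\|a\|_{H^1}\le C_{M,\lambda}$. Now sum
$$\int_{Y\cap B_1}a^4\lesssim\|f\|^2_{L^4(Y\cap B_1)}\|a\|^2_{H^1(B_1)}$$
over a cover by unit balls with bounded overlap. ∎

### 2.2. Linear waves

Let $S(\tau)$ be the unitary group on $\mathcal E$ of the equation $\psi_{\tau\tau}+A\psi=0$. We call its orbits *free waves*. With $D=\sqrt A$, Kirchhoff's formula reads
$$W(\tau)h(X):=\frac{\sin\tau D}{D}h(X)=\frac1{4\pi\sinh\tau}\int_{d(X,\cdot)=\tau}h,\qquad\tau>0.$$
The retarded propagator is $\mathcal Rf(\tau)=\int_0^\infty W(\sigma)f(\tau-\sigma)\,d\sigma$.

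Since $\Delta r>0$, the divergence theorem outside a ball shows that the integral of $|h|$ over any sphere is at most $\|\nabla h\|_1$. By (2.1), $\|\nabla f^3\|_1\lesssim\|f\|_H^3$. Therefore
$$\|W(\tau)f^3\|_\infty\lesssim\|f\|_H^3/\sinh\tau. \tag{2.2}$$
We also use Tataru's estimate [Tat]
$$\|W(\tau)\|_{L^{4/3}\to L^4}\le\kappa(\tau):=C\big((1+\tau)/\sinh\tau\big)^{1/2}. \tag{2.3}$$
It follows by Stein interpolation for the family $\Gamma(z)^{-1}\int_0^\infty e^{-\sigma}\sigma^{z-1}W(\tau+\sigma)\,d\sigma$, which equals $W(\tau)$ at $z=0$. The kernel is $O(1/\sinh\tau)$ on $\operatorname{Re}z=1$, and the multiplier is $O(1+\tau)$ on $\operatorname{Re}z=-1$.

Free waves with $C_c^\infty$ data satisfy $|\psi|+|\psi_\tau|\lesssim e^{-|\tau|}$, by Kirchhoff's formula. Every free wave satisfies
$$\|\psi(\tau)\|_4\to0,\qquad\vec\psi(\tau_n)\circ g_n\rightharpoonup0,\qquad\psi\in L^4(\mathbb R\times\mathbb H), \tag{2.4}$$
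where $\tau,\tau_n\to\infty$ and $g_n\in G$ is arbitrary. The first property follows by density. The second holds because, by the first, any weak limit generates the zero free wave. The first also gives
$$\cos(\tau D)A^{-1}=\int_{|\tau|}^\infty W(\sigma)\,d\sigma\quad\text{on }L^{4/3}.$$
Then (2.3) and $TT^*$ give $\psi\in L^2_\tau L^4$, which implies the third.

If $v$ solves (1.3) and $\varphi$ is a free wave, then
$$\frac d{d\tau}\langle\vec v,\vec\varphi\rangle=\int v^3\varphi_\tau. \tag{2.5}$$

In Minkowski space, put $N^\nu=L_t^{2/(1+\nu)}L_x^{2/(2-\nu)}$ for $\frac12\le\nu\le1$. By the standard Strichartz estimates, $\|\vec u(0)\|_{\mathcal H^\nu}+\|\Box u\|_{N^\nu}$ controls $\|\vec u\|_{L^\infty\mathcal H^\nu}$. It also controls $u$ in $L^4_{t,x}$, $L^3_tL^6_x$ and $L^8_{t,x}$ for $\nu=\frac12$, $\frac23$ and $1$ respectively. By Hölder's inequality,
$$\|Vu\|_{N^{2/3}}\le\|V\|_{L^2_{t,x}}\|u\|_{L^3L^6}. \tag{2.6}$$

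### 2.3. Conformal maps

The maps $\Psi$ and $\Psi_\pm(\tau,X)=e^{\pm\tau}(\pm X_0,X')$ identify $\mathbb R\times\mathbb H$ with $\Diamond$ and with the cones $|x|<\pm t$. Their conformal factors are $\varpi=\Omega$ and $\varpi=e^{\pm\tau}$. In each case $v=\varpi u$ satisfies $(\partial_\tau^2+A)v=\varpi^3\Box u$, and the Minkowski volume is $\varpi^4$ times the product volume. Thus space-time $L^4$ norms are preserved. The three regions are causally convex, so $\mathcal R$ corresponds to the Minkowski retarded propagator.

A *local solution* is one that is continuous in time with values in $H^1_{loc}\times L^2_{loc}$. By the energy inequality on spacelike hypersurfaces, local solutions are determined by their data and are preserved by these maps.

If $v=\Omega\,U\circ\Psi$, integration by parts gives
$$\|\vec v(0)\|_{\mathcal E}^2=\int_B\Big(\frac{1-|x|^2}2|\nabla_{t,x}U(0)|^2+U(0)^2\Big)dx. \tag{2.7}$$
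All data for which the right side is finite belong to $\mathcal E$, as one sees by truncation and a logarithmic cutoff.

A *test wave* is the real or imaginary part of $\Omega\,\Phi\circ\Psi$, where $\Phi=e^{i(x\cdot\xi\pm t|\xi|)}$. By (2.7), test waves $\varphi$ are free waves. They satisfy
$$|\varphi|+|\varphi_\tau|\lesssim\Omega,\qquad\text{where }\|\Omega(\tau)\|_4\lesssim e^{-|\tau|/2}. \tag{2.8}$$

### 2.4. Profiles

For $f=X_0^{-1}\phi(X'/X_0)$ we have
$$\|f\|_H^2=\int_B\big(|\nabla\phi|^2-(y\cdot\nabla\phi)^2+2\phi^2\big)dy,\qquad\int f^4=\int_B\phi^4dy.$$
Regard $\phi(y)$ as a function on $S^4\subset\mathbb R^3_y\times\mathbb R^2$. The measure of $S^4$ projects to $2\pi\,dy$, and the set $|y|=1$ has zero capacity. So $H$ is identified with the $SO(2)$-invariant part of $H^1(S^4)$, and profiles solve the Yamabe equation
$$-\Delta_{S^4}\phi+2\phi=\phi^3.$$
They are therefore smooth on $S^4$ [Tr], and hence on $\overline B$. The Green function on $S^4$ gives
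$$\phi(\omega)=\frac1{4\pi}\int_B\frac{\phi(y)^3}{1-y\cdot\omega}\,dy,\qquad|\omega|=1. \tag{2.9}$$

## 3. Global solutions are bounded

Since $H\not\subset L^2$, we replace the usual virial functional $\int v^2$ by a truncated one.

**Lemma 3.1.** *There is a smooth odd function $f$, vanishing near $0$, with $f'$ nondecreasing from $0$ to $1$ on $[0,\infty)$, such that*
$$\int f(v)v^3-\langle f(v),v\rangle_H\ge\tfrac78\int v^4-\tfrac{11}8\|v\|_H^2\qquad(v\in H).$$

*Proof.* By density we may take $v\in C_c^\infty$. Put $\ell(s)=\log(e+1/|s|)$ and $\Phi(s)=s^2/\ell(s)$. Then $|\Phi'|\le3|s|/\ell$. Since $\Delta b=2$,
$$\int\Phi'(v)(\nabla v+v\nabla b)\cdot\nabla b=\int\big(v\Phi'(v)-2\Phi(v)\big)=\int\frac{v^2}{\ell(v)^2(1+e|v|)}.$$
So $I=\int v^2/\ell(v)^2$ satisfies $I\le12I^{1/2}\|v\|_H+\int v^4$, whence
$$I\lesssim\|v\|_H^2+\int v^4. \tag{3.1}$$

Let $\eta>0$. Since $\int_0^\eta ds/(s\ell(s))=\infty$, we can choose $f$ so that, on $s>0$, the function $f''$ has compact support in $(0,\eta)$, has integral $1$, and satisfies $0\le f''\le\eta/(s\ell)$. Then $|s-f(s)|\le\eta$, so
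$$\int v^4-\int f(v)v^3\le\eta\int|v|^3\lesssim\eta\Big(I+\int v^4\Big). \tag{3.2}$$

Put $m=\frac54-f'\geq\frac14$, $M(s)=\int_0^sm$ and $P(s)=\int_0^s\sqrt m$. For $s>0$,
$$sM(s)-P(s)^2\le s\int_0^s\big(\sqrt{m(a)}-\sqrt{m(s)}\big)^2da\le\frac{\eta^2s}{\ell(s)^2}\int_0^s\log^2\frac sa\,da=\frac{2\eta^2s^2}{\ell(s)^2}.$$
Since $\int m(v)|\nabla v|^2=\int|\nabla P(v)|^2\ge\int P(v)^2$, we obtain
$$\tfrac54\|v\|_H^2-\langle f(v),v\rangle_H=\int\big(m(v)|\nabla v|^2-vM(v)\big)\ge-2\eta^2I.$$
Combine this with (3.1) and (3.2), and take $\eta$ small. ∎

**Proof of Theorem 1(a).** Put
$$F(s)=\int_0^sf,\qquad y=\int F(v),\qquad Z=\int f'(v)v_\tau^2,\qquad K=\|\vec v\|_{\mathcal E}^2.$$
We have $f(v)\in C(H)\cap C^1(L^2)$ and $v_\tau\in C(L^2)\cap C^1(H^*)$. So $y\in C^2$, and
$$y''=Z+\int f(v)v^3-\langle f(v),v\rangle_H.$$
Use Lemma 3.1, the identity $\int v^4=2K-4E$, and the bounds $Z\le\|v_\tau\|_2^2$ and $y\lesssim\int v^4$. With $\beta=3|E|$ and an absolute $c>0$, this gives
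$$y''\ge\tfrac94Z+c(y+K)-\beta. \tag{3.3}$$
The monotonicity of $f'$ gives $f^2\le2Ff'$, so $y'^2\le2yZ$.

Suppose that $cy>\beta$ and $y'>0$ at some time. Both inequalities then persist, and $yy''\ge\frac98y'^2$. So $y^{-1/8}$ is positive, concave and strictly decreasing on a half-line, which is impossible. Hence $0\le y\le\max(y(0),\beta/c)$.

Together with $y''\ge-\beta$ and the bound on $y'(0)$, this bounds $|y'|$. Integrating (3.3) then bounds $\int_\tau^{\tau+1}K$ uniformly. Finally $|K'|=2|\int v^3v_\tau|\lesssim K^2$, so Gronwall's inequality bounds $K$. All bounds depend only on $M$. ∎

**Corollary 3.2.** *The set of data of forward global solutions is closed in $\mathcal E$. A local solution on $[0,\infty)\times\mathbb H$ with $\vec v(0)\in\mathcal E$ belongs to $C([0,\infty);\mathcal E)$.*

*Proof.* The first claim follows from Theorem 1(a) and continuous dependence.

For the second, write $v=\Omega\,U\circ\Psi$. For $\frac12<\lambda<1$, let $v_\lambda$ correspond to $U_\lambda=\lambda U(\lambda\,\cdot)$. These dilations are uniformly bounded for the norm (2.7), so by density $\vec v_\lambda(0)\to\vec v(0)$ in $\mathcal E$ as $\lambda\to1$. Also $\iint v_\lambda^6=\iint\Omega^2U_\lambda^6\,dx\,dt<\infty$, because only values of $U$ on a compact subset of $\Diamond$ are involved. By Duhamel's formula, $\vec v_\lambda\in C([0,\infty);\mathcal E)$. Now apply the first claim and uniqueness. ∎

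## 4. Nonradiative solutions are stationary

**Lemma 4.1.** *A solution as in Theorem 1 belongs to $L^4(\{\tau>0,\ r>\tau+\rho\})$ for every $\rho\in\mathbb R$.*

*Proof.* Let $\psi$ be the free wave with the same data, and let $n_\rho(\tau)=\|v(\tau)\|_{L^4(r>\tau+\rho)}$. By finite speed of propagation and (2.3),
$$n_\rho(\tau)\le\|\psi(\tau)\|_{L^4(r>\tau+\rho)}+\int_0^\tau\kappa(\tau-\sigma)n_\rho(\sigma)^3d\sigma. \tag{4.1}$$
By (2.4), the first term on the right tends to $0$ uniformly in $\tau$ as $\rho\to\infty$. For large $\rho$, a continuity argument shows that $n_\rho$ is uniformly small. Young's inequality on bounded intervals and (2.4) then give $n_\rho\in L^4(0,\infty)$.

By the bound on spherical integrals in §2.2, a spherical shell of thickness $\epsilon$ meets each unit ball in a set of measure $O(\epsilon)$, whatever its radius. Fix $\eta$ with $4\eta^2\|\kappa\|_{L^1}\le\frac12$. By Theorem 1(a), Lemma 2.1 and $H\subset L^6$, there is $\epsilon>0$ such that $v(\tau)$ has $L^4$ norm at most $\eta$ on every such shell, for every $\tau$. Hence
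$$n_{\rho-\epsilon}^3\le4n_\rho^3+4\eta^2n_{\rho-\epsilon}.$$
By (4.1), $n_\rho\in L^4$ implies $n_{\rho-\epsilon}\in L^4$. Since $\epsilon$ does not depend on $\rho$, the lemma follows. ∎

We use the following case of Jeong–Kwon–Lee [JKL, Theorem 1.1]. If $L$ is the sum of $\Box$ and arbitrary constant-coefficient lower-order terms on $\mathbb R^{1+3}$, then $\|Z\|_{L^{10/3}}\le C\|LZ\|_{L^{5/4}}$ for $Z\in C_c^\infty$, with $C$ independent of those terms. In particular,
$$\|e^{\lambda x_1}Z\|_{L^{10/3}}\le C\|e^{\lambda x_1}\Box Z\|_{L^{5/4}}\qquad(\lambda\in\mathbb R). \tag{4.2}$$
By mollification, (4.2) holds for all compactly supported $Z\in L^{10/3}$ with $\Box Z\in L^{5/4}$.

Put $\|z\|_*=\sup_{k\in\mathbb Z}\|z\|_{L^4([k,k+1]\times\mathbb H)}$.

**Lemma 4.2.** *Let $z,f,P$ be functions on $\mathbb R\times\mathbb H$ such that:*

1. *$|f|\le P^2|z|$ and $\|z\|_*+\|P\|_*<\infty$;*
2. *$P\in L^4(\{r>|\tau|-R\})$ for every $R$;*
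3. *$z=\mathcal Rf$, and $\iint f\varphi=0$ for every test wave $\varphi$.*

*Then $z=0$.*

*Proof.* Transport $\Omega^{-1}z$, $\Omega^{-3}f$ and $\Omega^{-2}P^2$ to $\Diamond$ and extend them by zero. Call the results $Z$, $F$ and $V$, so that $|F|\le V|Z|$. By (1), $f$ is uniformly bounded in $L^{4/3}$ on unit time intervals. By (2.8) and Hölder's inequality on these intervals,
$$\|Z\|_{L^{10/3}}^{10/3}=\iint\Omega^{2/3}|z|^{10/3}<\infty,\qquad\|F\|_{L^{5/4}}^{5/4}=\iint\Omega^{1/4}|f|^{5/4}<\infty.$$
On $\Diamond$ we have $|x|\le e^{r-|\tau|}$. So (2) gives $V\in L^2(\{|x|>\delta\})$ for every $\delta>0$.

Let $Z_+$ and $Z_-$ be the retarded and advanced solutions of $\Box Z_\pm=F$ on $\mathbb R^{1+3}$. By (3), the Fourier transform of $F$ vanishes on the light cone. Hence
$$Z_+(t)-Z_-(t)=\int_{\mathbb R}\frac{\sin((t-t')|\nabla|)}{|\nabla|}F(t')\,dt'=0.$$
Since $Z_\pm$ is supported in $\{|x|\le1\pm t\}$, their common value is supported in $\overline\Diamond$. In $\Diamond$ it equals $Z$, because $z=\mathcal Rf$. Thus $\Box Z=F$ on all of $\mathbb R^{1+3}$.

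Suppose $Z\ne0$. After a rotation, the maximum $a$ of $x_1$ on $\operatorname{supp}Z$ is positive. By (4.2), for $\lambda>0$,
$$\|e^{\lambda x_1}Z\|_{L^{10/3}}\le C\|V\|_{L^2(a-\epsilon<x_1<a)}\|e^{\lambda x_1}Z\|_{L^{10/3}}+Ce^{\lambda(a-\epsilon)}\|F\|_{L^{5/4}}.$$
For small $\epsilon$ the first term on the right can be absorbed. Letting $\lambda\to\infty$ gives $Z=0$ for $x_1>a-\epsilon$, a contradiction. ∎

**Proposition 4.3.** *Let $\vec V\in C(\mathbb R;\mathcal E)$ solve (1.3). If $S(-\tau)\vec V(\tau)\rightharpoonup0$ as $\tau\to\pm\infty$, then $V$ is independent of $\tau$.*

*Proof.* By Theorem 1(a), $\vec V$ is bounded. Letting the initial time tend to $-\infty$ in Duhamel's formula gives $V=\mathcal R(V^3)$.

Let $\varphi$ be a test wave and put $V_h=V(\cdot+h)$. Integrating (2.5) over $\mathbb R$ gives $\iint V_h^3\varphi_\tau=0$ for all $h$. By (2.8), this integral is minus the $h$-derivative of $\iint V_h^3\varphi$, which is therefore constant.

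Apply Lemma 4.2 with $z=V_h-V$, $f=V_h^3-V^3$ and $P=2(|V_h|+|V|)$. Hypothesis (2) is Lemma 4.1 in both time directions. We get $V_h=V$. ∎

## 5. Proof of Theorem 1(b) and (c)

**Step 1: the radiation.** If $\varphi$ is a free wave with $C_c^\infty$ data, the right side of (2.5) is $O(e^{-\tau})$. By boundedness and density, $S(-\tau)\vec v(\tau)$ has a weak limit, which we take as $\vec v_L(0)$. Put $z=v-v_L$, and let $\psi$ be the free wave with data $\vec v(0)$.

**Step 2: all weak limits are stationary.** Take any $\tau_n\to\infty$ and $g_n\in G$, and put $v_n(\sigma)=v(\tau_n+\sigma)\circ g_n$. After extraction, $\vec v_n(0)$ converges weakly and, by the Rellich and Ascoli theorems, $v_n\to V$ in $C_{loc}(\mathbb R;L^4_{loc})$. Passing to the limit in Duhamel's formula, $\vec V\in C(\mathbb R;\mathcal E)$ solves (1.3), and $\vec v_n(\sigma)\rightharpoonup\vec V(\sigma)$ for all $\sigma$.

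Let $\varphi$ be as in Step 1 and let $T>0$. Integrating (2.5) for $v_n$ over $[T,\infty)$ and over $[-\tau_n,-T]$ gives
$$|\langle\vec v_n(T)-\vec v_L(\tau_n+T)\circ g_n,\vec\varphi(T)\rangle|+|\langle\vec v_n(-T)-\vec\psi(\tau_n-T)\circ g_n,\vec\varphi(-T)\rangle|\lesssim e^{-T}.$$
By (2.4), $|\langle\vec V(\pm T),\vec\varphi(\pm T)\rangle|\lesssim e^{-T}$. Proposition 4.3 now gives $\vec V\equiv(Q,0)$ with $Q\in\Sigma\cup\{0\}$.

Since the $g_n$ were arbitrary, Lemma 2.1 yields
$$\sup_{|\sigma|\le1}\|v(\tau+\sigma)-v(\tau)\|_4\to0\qquad(\tau\to\infty). \tag{5.1}$$

**Step 3: extraction of solitons.** Suppose that we have found $Q_1,\dots,Q_J\in\Sigma$ and isometries with mutually diverging centres $g_{j,n}o$, such that $\vec z(\tau_n)\circ g_{j,n}\rightharpoonup(Q_j,0)$. We start with $J=0$. The remainder $\vec\rho_n=\vec z(\tau_n)-\sum_j(Q_j\circ g_{j,n}^{-1},0)$ satisfies $\vec\rho_n\circ g_{j,n}\rightharpoonup0$, so
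$$\|\vec z(\tau_n)\|_{\mathcal E}^2=\sum_j\|Q_j\|_H^2+\|\vec\rho_n\|_{\mathcal E}^2+o(1). \tag{5.2}$$

If $\|\rho_n\|_4\not\to0$, Lemma 2.1 gives $g_n$ such that a subsequence of $\rho_n\circ g_n$ has a nonzero weak limit. The points $g_no$ must diverge from the previous centres. By Step 2, the limit is then another element of $\Sigma$. By (5.2) the process stops after finitely many steps, with $\|\rho_n\|_4\to0$.

By (2.4) and (5.1), for each fixed $\sigma$,
$$v(\tau_n+\sigma)=\sum_jQ_j\circ g_{j,n}^{-1}+o_{L^4}(1). \tag{5.3}$$

**Step 4: the remainder has no energy.** Put $N=v^3$. Then $N$ is bounded in $L^1\cap L^2$, and $N_\tau=3v^2v_\tau$ is bounded in $L^1\cap L^{6/5}$. Since $S(-\tau)\vec z(\tau)\rightharpoonup0$ and $\psi-v_L$ is a fixed free wave,
$$\|\vec z(\tau)\|_{\mathcal E}^2=\langle\vec z(\tau),\vec v(\tau)-\vec\psi(\tau)\rangle+o(1)=\int_0^\tau\langle\vec z(\tau),S(\sigma)(0,N(\tau-\sigma))\rangle\,d\sigma+o(1).$$
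To evaluate the integrand, integrate (2.5) over $\tau'\in[\tau,\infty)$ with $\varphi(\tau')=W(\tau'-\tau+\sigma)N(\tau-\sigma)$. Then integrate by parts in $\tau'$. The term at infinity vanishes by (2.2). We obtain
$$\|\vec z(\tau)\|_{\mathcal E}^2=\int N(\tau)(v-\psi)(\tau)+\int_0^\tau\!\!\int_0^\infty k_\tau(\sigma,\sigma')\,d\sigma'\,d\sigma+o(1), \tag{5.4}$$
where
$$k_\tau(\sigma,\sigma')=\int N_\tau(\tau+\sigma')\,W(\sigma+\sigma')N(\tau-\sigma).$$
The energy estimate $W:L^2\to L^6$ and (2.2) give $|k_\tau|\lesssim e^{-\sigma-\sigma'}$.

Fix $\sigma,\sigma'>0$. The functions $h_n=W(\sigma+\sigma')N(\tau_n-\sigma)$ are bounded in $H\cap L^\infty$. By (5.3),
$$k_{\tau_n}(\sigma,\sigma')=3\sum_j\int\big(v_\tau(\tau_n+\sigma')\circ g_{j,n}\big)\,Q_j^2\,(h_n\circ g_{j,n})+o(1).$$
The first factor tends weakly to $0$ in $L^2$ by Step 2. The product of the other two is precompact in $L^2$. So $k_{\tau_n}\to0$ pointwise. By dominated convergence, (5.4) becomes
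$$\|\vec z(\tau_n)\|_{\mathcal E}^2=\int v(\tau_n)^4+o(1)=\sum_j\int Q_j^4+o(1)=\sum_j\|Q_j\|_H^2+o(1).$$
Comparison with (5.2) gives $\|\vec\rho_n\|_{\mathcal E}\to0$, which is (1.4). The energy identity follows because $\langle\vec z,\vec v_L\rangle\to0$.

**Step 5: the solitons move slowly.** Assume $J\ge1$. Let $\theta(s)=(1+e^{-s})^{-1}$ and $m(\tau,R)=\int\theta(r-R)v(\tau)^4$. For large $\tau$, define $R(\tau)$ by $m(\tau,R(\tau))=c_0/2$.

In any decomposition (5.3), $\max_jr(g_{j,n}o)-R(\tau_n)$ is bounded. Indeed, along a subsequence on which it tended to $+\infty$ we would have $\liminf m\ge c_0$, and if it tended to $-\infty$ we would have $m\to0$. It follows that $-\partial_Rm(\tau,R)\ge c>0$ for $|R-R(\tau)|\le1$ and all large $\tau$.

By (5.1), $\sup_{|\sigma|\le1}|R(\tau+\sigma)-R(\tau)|\to0$. Hence $R(\tau)/\tau\to0$, which completes the proof of (b).

**Step 6: the radial case.** If $v$ is radial, the centres are bounded. Otherwise rotations would produce arbitrarily many disjoint copies of a soliton. So $\vec z(\tau)$ is precompact, and its limit set is a connected set of radial stationary solutions. It suffices to show that there are only countably many of these.

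For such a solution $Q$, the function $h=Q\sinh r$ is bounded and solves
$$h''+h^3/\sinh^2r=0,\qquad h(0)=0,\quad h'(0)=a.$$
For any $a\in\mathbb R$, the quantity $h'^2+h^4/(2\sinh^2r)$ is nonincreasing, so $|h|\le|a|r$. Apply the analytic implicit function theorem to the corresponding Volterra equation, in the norm $\sup|h|/r$. It shows that
$$h'(\infty)=a-\int_0^\infty h^3\sinh^{-2}r\,dr=a+O(a^3)$$
is real-analytic in $a$. Its zeros are therefore countable. ∎

For the applications we need one more estimate.

**Lemma 5.1.** *Let $v$ be as in Theorem 1.*

1. *For every $\delta>0$, $v\in L^4(\{r>\delta\tau\})$.*
2. *If $J=0$, then $v\in L^4([0,\infty)\times\mathbb H)$.*
3. *If $v$ is radial, then $v=v_1+v_2$ with $v_1\in L^4([0,\infty)\times\mathbb H)$ and $\sup_\tau\|e^{r/8}v_2(\tau)\|_4<\infty$.*

*Proof.* Extend all functions by zero to $\tau<0$. Take $0<\delta\le1$, or $\delta=0$ in the radial case. By Theorem 1, for large $R$ the norm $\|v(\tau)\|_{L^4(r>R+\delta\tau)}$ is uniformly small. Let $\chi$ be the indicator of $\{r>R+\delta\tau\}$, and put $\mathcal Kh=\mathcal R(\chi v^2h)$. Then
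$$(1-\mathcal K)v=\psi+\mathcal R((1-\chi)v^3).$$

Across the kernel of $W(\sigma)$, the weight $p=e^{(r-\delta\tau)/8}$ changes by a factor at most $e^{\sigma/4}$, and $e^{\sigma/4}\kappa(\sigma)$ is integrable. So $\mathcal K$ is a contraction on each of $L^\infty L^4$, $L^4L^4$ and $p^{-1}L^\infty L^4$. Also $\mathcal R((1-\chi)v^3)$ lies in the last space.

Inverting $1-\mathcal K$ gives $v=v_1+v_2$, with $v_1\in L^4L^4$ and $pv_2\in L^\infty L^4$. This proves (3), and proves (1) with $2\delta$ in place of $\delta$. If $J=0$, then $\|v(\tau)\|_4\to0$, and (2) follows from $\|v\|_4\le\|\psi\|_4+\kappa*\|v\|_4^3$. ∎

## 6. Blow-up: proof of Theorem 2

### 6.1. Parts (a) and (b)

We first recall why $u\notin L^4(\Gamma)$ when $\Gamma$ is the backward cone, in $t\geq0$, of a point on the blow-up surface. Suppose otherwise, and cut off the data far from $\Gamma$. The solution of $\Box\tilde u=1_\Gamma u^3$ with these data lies in $L^4_{t,x}$ and equals $u$ on $\Gamma$.

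For a slightly larger cone $\Gamma'$, the error $1_{\Gamma'\setminus\Gamma}\tilde u^3$ is small in $L^{4/3}$. The standard Strichartz perturbation argument gives an $L^4$ solution of $\Box u'=1_{\Gamma'}u'^3$ with the same data. By (2.6), applied on finitely many time intervals, $u'\in L^3L^6$, so $u'$ has finite energy. This extends $u$ past the vertex, a contradiction.

Now normalize as in (a). By (2.7) and Corollary 3.2, Theorem 1 applies to $v$. By Lemma 5.1(2), $J\ge1$.

Suppose that $T(x_1)=1-|x_1|$ for some $x_1\neq0$. The backward cone of $(T(x_1),x_1)$ lies in $\Diamond\cap\{t\le T(x_1)\}$. Since $t-|x|=\tanh\frac{\tau-r}2$, it lies in $\{r>\tau+\rho\}$ for some $\rho$. By Lemma 4.1, $u$ is in $L^4$ there, a contradiction. This proves (b).

### 6.2. Similarity variables

Keep the normalization, and put
$$\vec w(s,y)=(e^{-s}u,e^{-2s}\partial_tu)(1-e^{-s},e^{-s}y),\qquad\mathcal X=H^1(B)\times L^2(B).$$
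The second component is $w_s+w+y\cdot\nabla w$. The linear wave equation induces a semigroup $\mathcal S(s)$ on $\mathcal X$. Extending the data to $\mathbb R^3$ and using conservation of energy gives $\|\mathcal S(s)\|\lesssim e^{-s/2}$. The function $\vec w$ satisfies Duhamel's formula for $\mathcal S$ with source $(0,w^3)$.

**Lemma 6.1.** *Let $V\in L^\infty(B)$, and let $\vec z:\mathbb R\to\mathcal X$ be bounded and continuous, with*
$$\vec z(s)=\int_{-\infty}^s\mathcal S(s-s')(0,Vz(s'))\,ds'.$$
*If $z(s)|_{\partial B}=0$ for all $s$, then $\vec z=0$. In particular, no nonzero profile vanishes identically on $\partial B$.*

*Proof.* In the cone $|x|<-t$, the function $\zeta=|t|^{-1}z(-\log|t|,x/|t|)$ is the retarded solution of $\Box\zeta=t^{-2}V(x/|t|)\zeta$. Under $\Psi_-$ it corresponds to $\tilde z=z/\cosh r$, where $s=\tau-\log\cosh r$ and $y=X'/X_0$. Thus $\tilde z=\mathcal Rf$ with $f=V\tilde z/\cosh^2r$.

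We apply Lemma 4.2 with $P=\|V\|_\infty^{1/2}/\cosh r$, which satisfies its hypotheses. On the slab $k\le\tau\le k+1$ we have $s\le k+1$ and $1-|y|^2\le e^{2(s-k)}$. Since $z(s)$ is bounded in $L^6(B)$,
$$\iint_{\rm slab}\tilde z^4=\iint_{\rm slab}z^4\,dy\,ds\lesssim\int_{-\infty}^{k+1}e^{2(s-k)/3}ds\lesssim1.$$

It remains to check orthogonality to a test wave $\varphi$. The map $\Psi\circ\Psi_-^{-1}$ preserves $x/|x|$ and sends each null coordinate $a=t\pm|x|$ to $(1+a)/(1-a)$. Its conformal factor is $2/((1+|t|)^2-|x|^2)$. So, with $d=|t|-|x|$, the wave $\tilde\varphi$ in the cone corresponding to $\varphi$ satisfies
$$|\tilde\varphi|+(1+d)|\partial_t\tilde\varphi|\lesssim(1+|t|)^{-1}(1+d)^{-1}.$$
Since $\zeta$ vanishes on the lateral boundary, Hardy's inequality gives $\|\zeta(t)/d\|_{L^2}\lesssim\|\nabla_{t,x}\zeta(t)\|_{L^2}\lesssim|t|^{-1/2}$. Hence
$$\Big|\int_{|x|<|t|}(\zeta_t\tilde\varphi-\zeta\tilde\varphi_t)\,dx\Big|\lesssim|t|^{-1/2}\min(1,|t|^{3/2}),$$
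which tends to $0$ as $t\to0$ and as $t\to-\infty$. The lateral boundary is null, so its contribution to Green's formula depends only on the trace of $\zeta$, and vanishes. Thus $\iint f\varphi=\iint\tilde\varphi\,\Box\zeta=0$, and Lemma 4.2 applies.

For the last assertion, take $z=\phi$ and $V=\phi^2$. ∎

### 6.3. Part (c)

Let $x_0$ be non-characteristic. By Merle and Zaag [MZ1, MZ2] (see also [Z, §3.1]),
$$C^{-1}\le\|\vec w(s)\|_{\mathcal X}\le C.$$
Put
$$I(w)=\int_B\Big(\tfrac12\big(|\nabla w|^2-(y\cdot\nabla w)^2\big)+w^2-\tfrac14w^4\Big)dy.$$
The equation for $w$ and the Lyapunov identity of [MZ1] are
$$w_{ss}+3w_s+2y\cdot\nabla w_s=-I'(w),\qquad\frac d{ds}\Big(I(w)+\frac12\int_Bw_s^2\Big)=-\int_{\partial B}w_s^2. \tag{6.1}$$
Define
$$e(s)=\int_s^\infty\!\!\int_{\partial B}w_s^2<\infty,\qquad\delta(s)=\max_{0\le h\le1}\|\vec w(s+h)-\vec w(s)\|_{\mathcal X}.$$

**Step 1: compactness.** Let $s_n\to\infty$. The maps $e^{s_n}(\Psi(s_n+\log2+\sigma,X)-(1,0))$ converge to $\Psi_-(\sigma,X)$ in $C^\infty_{loc}$. By Step 2 of Section 5, a subsequence of $w(s_n+\cdot)$ converges in $L^4_{loc}(\mathbb R\times B)$ to a profile $\phi$, possibly zero.

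Strichartz estimates bound $w(s_n+\cdot)$ in $L^8([-L,L]\times B)$ for each $L$. So the cubes converge in $L^2([-L,L]\times B)$. Duhamel's formula and the decay of $\mathcal S$ now give
$$\vec w(s_n+s)\to(\phi,\phi+y\cdot\nabla\phi)\quad\text{in }\mathcal X,$$
locally uniformly in $s$. Thus the limit set of $\vec w$ is compact and consists of nonzero profiles, $I$ is constant on it, and $\delta(s)\to0$.

**Step 2: the boundary dissipation controls the motion.** We claim that for some integer $L$ and all $s\ge2L$,
$$\delta(s)\le L\big(e(s-L)-e(s+L)\big)^{1/2}+\tfrac1{10}\sup_{|s'-s|\le L}\delta(s'). \tag{6.2}$$
Otherwise (6.2) fails for $L=n$ at some $s_n\ge2n$. Choose $h_n$ attaining the maximum in $\delta(s_n)$, and set
$$\vec z_n(s)=\big(\vec w(s_n+s+h_n)-\vec w(s_n+s)\big)/\delta(s_n).$$
Then $\|\vec z_n(0)\|_{\mathcal X}=1$, $\|\vec z_n(s)\|_{\mathcal X}\le10$ for $|s|\le n$, and $\|z_n\|_{L^2([-n,n-1]\times\partial B)}\le1/n$.

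After extraction, $z_n$ converges in $C_{loc}(\mathbb R;L^2(B))$ to a function $z$ which is bounded in $H^1(B)$ and has zero trace. The source in the equation for $\vec z_n$ is $V_nz_n$, where $V_n\to3\phi^2$ in $C_{loc}(\mathbb R;L^3(B))$ by Step 1. Since $\phi$ is bounded, $V_nz_n\to3\phi^2z$ in $C_{loc}(\mathbb R;L^2(B))$.

By Duhamel's formula and the decay of $\mathcal S$, $\vec z_n(s)$ converges strongly to $\int_{-\infty}^s\mathcal S(s-s')(0,3\phi^2z)\,ds'$. This limit vanishes by Lemma 6.1, contradicting $\|\vec z_n(0)\|_{\mathcal X}=1$.

**Step 3: convergence.** We use the Łojasiewicz–Simon inequality [Si] in the following form [FM]. Let $I$ be analytic on a Hilbert space, and let $\phi$ be a critical point with Fredholm Hessian. Then, for some $\theta\in(0,\frac12]$,
$$|I(w)-I(\phi)|^{1-\theta}\le C\|I'(w)\|\quad\text{near }\phi.$$
This applies on $H$, identified as in §2.4: $I$ is a polynomial, and its Hessian at a bounded $\phi$ is the identity minus a compact operator. By compactness, $\theta$ and $C$ can be chosen uniformly near the limit set.

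Average the first equation of (6.1) over $[s,s+1]$ against a smooth bump of integral one. Integrate by parts so that the left side involves only $w(s+h)-w(s)$ and its spatial gradient. Since $I'$ is Lipschitz on bounded sets, this gives $\|I'(w(s))\|_{H^*}\lesssim\delta(s)$. Comparing $w_s(s)$ with $w(s+1)-w(s)$ gives $\|w_s(s)\|_{L^2}\lesssim\delta(s)$. Therefore, for large $s$,
$$e(s)^{1-\theta}\lesssim\delta(s). \tag{6.3}$$

Let $M_j=\sup_{[jL,(j+1)L]}\delta$ and $e_j=e(jL)$. By (6.2),
$$M_j^2\le2L^2(e_{j-1}-e_{j+2})+\tfrac1{50}(M_{j-1}^2+M_j^2+M_{j+1}^2).$$
Summing over $j>k$ gives $\Lambda_k:=\sum_{j\ge k}M_j^2\lesssim e_k+M_k^2$. By (6.3), $\Lambda_k^{1-\theta}\lesssim M_k$. So, whenever $\Lambda_k>0$,
$$M_k\lesssim M_k^2\Lambda_k^{\theta-1}\lesssim\Lambda_k^\theta-\Lambda_{k+1}^\theta.$$
Hence $\sum M_k<\infty$, and $\vec w(s)$ converges in $\mathcal X$. ∎

## 7. Global solutions: proof of Theorem 3

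### 7.1. Part (a)

Assume first that
$$u\in L^4(\{t\ge t_0,\ |x|>t-1\}). \tag{7.1}$$
Then $u$ is in $L^4$ below every hyperboloid $t^2-|x|^2=e^{2\tau}$. So we can choose $\tau_0$ with $e^{\tau_0}>t_0$ and $v(\tau_0)\in L^4$. We show that $\vec v(\tau_0)\in\mathcal E$. We use a multiplier which is the scaling field inside the cone and is of Dafermos–Rodnianski type [DR] outside.

Write $x=\varrho\omega$ with $|\omega|=1$, and put
$$\Theta=\varrho u,\quad\partial_\pm=\partial_t\pm\partial_\varrho,\quad\alpha=t+\varrho,\quad\beta=(t-\varrho)_+,\quad P=\varrho^{-2}\big(|\nabla_\omega\Theta|^2-\tfrac12\Theta^4\big).$$
After integration in $\omega$, the equation gives $\partial_\mp(\partial_\pm\Theta)^2+\partial_\pm P\pm2P/\varrho=0$. Consequently
$$\partial_-\big(\alpha(\partial_+\Theta)^2+\beta P\big)+\partial_+\big(\beta(\partial_-\Theta)^2+\alpha P\big)+\frac{2t}\varrho1_{\varrho>t}P=0.$$
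Integrate this over the part of $\{t>t_0,\ \alpha<\alpha_0\}$ below the hyperboloid $\tau=\tau_0$. This is justified by approximating the data by smooth data. The terms are as follows.

- The axis contributes nothing.
- The flux through $t=t_0$ is bounded, by (1.5) and Hardy's inequality.
- The negative part of the bulk term is at most $\iint u^4\,dx\,dt$ over the region.
- The negative part of the flux through $\alpha=\alpha_0$ is at most $C\alpha_0\int_{\alpha=\alpha_0}u^4$. It tends to zero along a sequence $\alpha_0\to\infty$, because $u\in L^4$ below the hyperboloid.
- On the hyperboloid $\Theta=v\sinh r$, and the flux is
$$2\iint\Big(\Theta_\tau^2+\Theta_r^2+\frac{|\nabla_\omega\Theta|^2}{\sinh^2r}\Big)dr\,d\omega-\int v^4.$$

Hence this last double integral is finite over the whole hyperboloid. For compactly supported data it equals $\|\vec v\|_{\mathcal E}^2$. Cutting off at $r\sim R$ and using $\int\Theta^2r^{-2}dr\le4\int\Theta_r^2dr$ shows that $\vec v(\tau_0)\in\mathcal E$. Corollary 3.2 now gives (a), under assumption (7.1).

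In general, small data theory in $\mathcal H^{1/2}$ and finite speed of propagation give $u\in L^4(\{|x|>t+R\})$ for some $R$. So $u(\cdot-R-1)$ satisfies (7.1). Since $t-|x|=e^{\tau-r}$, Lemma 4.1 shows that this translate lies in $L^4(\{|x|>t-C\})$ for every $C$. Hence $u$ itself satisfies (7.1).

### 7.2. Part (b)

Let $\chi$ be the indicator of $\{t\ge t_1,\ |x|<t-\sqrt t\}$, with $t_1$ large. Inside the cone, $t-|x|\le\sqrt t$ implies $r\ge\tau/3$. So (7.1) and Lemma 5.1(1) give
$$(1-\chi)u\in L^4_{t,x}. \tag{7.2}$$

On $\operatorname{supp}\chi\cap\{T\le t\le2T\}$ we have $T^{3/2}\le e^{2\tau}\le4T^2$. By Theorem 1(a), on this set
$$\iint u^4\,dx\,dt\lesssim\log T,\qquad\iint u^6\,dx\,dt=\iint e^{-2\tau}v^6\lesssim T^{-3/2}.$$
So on $[T,2T]$ the function $\chi u^3$ is $O((\log T)^{3/4})$ in $N^{1/2}$ and $O(T^{-1/4})$ in $N^1$. Interpolation and dyadic summation give $\chi u^3\in N^\nu$ for $\frac12<\nu\le1$.

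Apply the Strichartz estimate with $\nu=\frac23$, starting at a large time. By (2.6) and (7.2), the term $(1-\chi)u^3$ can be absorbed, so $u\in L^3L^6$. Thus $(1-\chi)u^3\in N^{1/2}\cap N^1$. Hence $u^3\in N^\nu$ for $\frac12<\nu\le1$, which proves (b).

### 7.3. Part (c)

If $J=0$, Lemma 5.1(2) gives $u\in L^4_{t,x}$, so $u$ scatters in $\mathcal H^{1/2}$.

Let $J\ge1$. For $t\le\infty$ put
$$F_t(\xi)=\int_{t_1}^t\!\!\int\chi u^3e^{-i(t'|\xi|-x\cdot\xi)}dx\,dt',\qquad d\mu=d\xi/|\xi|.$$
For $t=\infty$ the integral converges in $L^2(d\xi)$. By (7.2) and Plancherel's theorem, it suffices to show that $\|F_t\|^2_{L^2(\mu)}\gtrsim\log t$ for large $t\le\infty$.

For $a\in C_c^\infty(\mathbb R^3\setminus\{0\})$ let $\Phi_a=\int e^{-i(t|\xi|-x\cdot\xi)}a\,d\mu$. This linear wave has Schwartz data, so $e^\tau|\Phi_a(e^\tau X)|\lesssim\Omega$. Let $q=t^{-1}\phi(x/t)$, where $\phi$ is a nonzero profile. Insert a factor $e^{-\epsilon t}$, integrate along rays and use (2.9). This gives
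$$\iint_{|x|<t}q^3\Phi_a\,dx\,dt=-4\pi i\int\phi(\xi/|\xi|)\,a(\xi)\,|\xi|^{-2}d\xi. \tag{7.3}$$
Fix a sequence $a^1,a^2,\dots$ dense in $C_c^\infty(\mathbb R^3\setminus\{0\})$. By Lemma 6.1, (7.3) is nonzero for some $a^i$.

Identify $\xi$ with the null vector $(|\xi|,\xi)$, so that $G$ acts on frequencies and preserves $\mu$. Put $a_{k,g}(\xi)=e^ka(e^kg^{-1}\xi)$. Then $\Phi_{a_{k,g}}=e^{-k}\Phi_a(e^{-k}g^{-1}\cdot)$.

We claim that there is $m$ such that, for every integer $k$ with $m\le k\le\frac12\log t$,
$$\Big|\int F_t\,a^i_{k,g}\,d\mu\Big|\ge\frac1m\quad\text{for some }i\le m\text{ and }g\in G. \tag{7.4}$$
If not, (7.4) fails for $m=n$ at some $k_n\ge n$ and $t_n\ge e^{2k_n}$. Apply (1.4) at the times $k_n$, and let $g_n=g_{1,n}$. For fixed $(\sigma,X)$, both $t$ and $t-|x|$ are $e^{k_n(1+o(1))}$ at the point $e^{k_n+\sigma}g_nX$, because $r(g_no)/k_n\to0$. So the cutoff $\chi1_{t\le t_n}$ eventually equals $1$ there. By (2.8) and Step 2 of Section 5, $\int F_{t_n}a^i_{k_n,g_n}d\mu$ converges, for each $i$, to (7.3) with $a=a^i$ and $\phi$ the profile of $Q_1$. One of these limits is nonzero, a contradiction.

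For $a,a'\in\{a^1,\dots,a^m\}$ and all $g,g'\in G$,
$$|\langle a_{k,g},a'_{l,g'}\rangle_{L^2(\mu)}|\lesssim e^{-|k-l|}. \tag{7.5}$$
To see this, reduce by invariance to $l=0$, $g'=1$ and $k\ge0$, and put $X=go$. The integrand is $O(e^k)$. It is supported where $|\xi|\sim1$ and $X_0-X'\cdot\xi/|\xi|\lesssim e^{-k}$. This set has measure $O(e^{-2k})$, since $\int_{S^2}(X_0-X'\cdot\omega)^{-2}d\omega=4\pi$.

By (7.5) and Schur's test, the functions selected in (7.4), one for each $k$, satisfy Bessel's inequality up to a constant. Hence $\|F_t\|^2_{L^2(\mu)}\gtrsim\log t$.

### 7.4. Part (d)

Let $q=t^{-1}\phi(x/t)1_{|x|<t}$. Since $Q=\mathcal R(Q^3)$, $q$ is the retarded solution of $\Box q=q^3$. Extend $u$ by zero for $t<t_0$.

We claim that $\|u-q\|_{L^4([T,2T]\times\mathbb R^3)}\to0$. The region below $\tau=\tau_0$ and the term $v_1$ of Lemma 5.1(3) contribute $o(1)$. So does the region $r\le R$, since $v(\tau)\to Q$ in $L^4$. For $j\le r\le j+1$, the condition $T\le e^\tau\cosh r\le2T$ confines $\tau$ to an interval of bounded length. So $v_2$ and $Q$ contribute $O(e^{-R/8})$ on $r>R$. This proves the claim.

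It follows that $f=u^3-q^3$ satisfies $\|f\|_{L^{4/3}([T,2T]\times\mathbb R^3)}\to0$. Write Duhamel's formula for $u-q$. The linear part tends to zero in $L^3$, by density. The contribution of $[t/2,t]$ tends to zero in $\dot H^{1/2}\subset L^3$.

The Euclidean propagator $\sin(t|\nabla|)/|\nabla|$ has norm $O(t^{-1/2})$ from $L^{4/3}$ to $L^4$, and norm $O(t)$ on $L^{4/3}$. Hence it has norm $O(t^{-1/4})$ from $L^{4/3}$ to $L^3$. The remaining contribution is thus at most $Ct^{-1/4}\int_0^{t/2}\|f(t')\|_{L^{4/3}}dt'$. This tends to zero, by Hölder's inequality on dyadic intervals. ∎

## 8. Multi-solitons: proof of Theorem 4

No element of $\Sigma$ is odd under a reflection fixing $o$. Its profile would solve the Yamabe equation on a hemisphere of $S^4$, with zero boundary values. Stereographic projection would give a nonzero solution of $-\Delta U=U^3$ in a ball of $\mathbb R^4$, vanishing on the boundary. Pohozaev's identity makes the normal derivative vanish too, and unique continuation gives $U=0$.

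Take a dihedral subgroup of $O(3)$ of order $2k$, generated by reflections. Choose $0\ne f\in C_c^\infty(\mathbb H)$ odd under each of its reflections. Consider the solutions of (1.3) with data $(\lambda f,0)$, $\lambda\ge0$.

The set $\Lambda$ of $\lambda$ giving forward global solutions is closed, by Corollary 3.2. It omits large $\lambda$, since $E\ge0$ in Theorem 1.

The subset $\Lambda_0$ on which $J=0$ contains $0$ and is open. Indeed, if $J=0$ and $T$ is large, the free wave with data $\vec v(T)$ is uniformly small in $L^4$ for $\tau\ge T$. The same is then true for nearby solutions. By (2.3), these solutions stay small in $L^4$. So they are global by conservation of energy, and have $J=0$.

By connectedness, $\Lambda\ne\Lambda_0$. We obtain a smooth global solution $v$ with $J\ge1$.

In (1.4), the distance from each centre to each mirror tends to infinity. Otherwise we could recentre by isometries commuting with that reflection, and obtain an odd element of $\Sigma$. The $2k$ images of a centre therefore diverge from one another, and $J\ge2k$. Also $v(\tau)\to0$ in $L^4_{loc}$.

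Through $\Psi$, the solution $v$ gives a solution of (1.1) with data in $C_c^\infty(B)$. It blows up at $(1,0)$, since it is not in $L^4$ of the backward cone.

Through (1.2), $v$ gives a solution $u$ above the hyperboloid $\tau=0$. By finite speed of propagation, $u$ is supported in $\{t-|x|\ge c\}$ for some $c>0$. For large $t_0$, its extension by zero solves (1.1) on $[t_0,\infty)\times\mathbb R^3$, with $C_c^\infty$ data. Its rescalings tend to zero locally in the cone.

It remains to prove the last assertion. Suppose that $\|\partial_tu(t)\|_{L^{3/2}(|x|<t-t^{3/4})}$ is bounded. Let $g_n=g_{1,n}$ and $d_n=r(g_no)$, so that $d_n\to\infty$ and $d_n/\tau_n\to0$. The functions $u_n=e^{\tau_n}u(e^{\tau_n}g_n\cdot)$ converge locally in the cone to a self-similar solution $q\neq0$. After extraction, $\ell_n=g_n^{-1}o/\cosh d_n$ tends to a future null vector $\ell$.

Let $K$ be a compact subset of the open cone. On $K_n=e^{\tau_n}g_nK$ we have $t\sim e^{\tau_n+d_n}$ and, for large $n$, $t-|x|>t^{3/4}$. Hence
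$$e^{\tau_n}(\cosh d_n)^{3/2}\iint_K|\ell_n\cdot\nabla_{t,x}u_n|^{3/2}=\iint_{K_n}|\partial_tu|^{3/2}\lesssim e^{\tau_n+d_n}.$$
It follows that $\ell\cdot\nabla_{t,x}q=0$. Since $q=O(1/t)$, this forces $q=0$, a contradiction. ∎

## References

- [BBMW] P. Bizoń, P. Breitenlohner, D. Maison, A. Wasserman, *Self-similar solutions of the cubic wave equation*, Nonlinearity 23 (2010).
- [BZ] P. Bizoń, A. Zenginoğlu, *Universality of global dynamics for the cubic wave equation*, Nonlinearity 22 (2009).
- [C] T. Cazenave, *Uniform estimates for solutions of nonlinear Klein–Gordon equations*, J. Funct. Anal. 60 (1985).
- [CHS] X. Chen, J. Holmer, S. Shen, *Radiation and persistent shape dynamics for the five-dimensional energy-critical nonlinear wave equation*, arXiv:2611.17243.
- [DJKM] T. Duyckaerts, H. Jia, C. Kenig, F. Merle, *Soliton resolution along a sequence of times for the focusing energy critical wave equation*, Geom. Funct. Anal. 27 (2017).
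- [DKM] T. Duyckaerts, C. Kenig, F. Merle, *Classification of radial solutions of the focusing, energy-critical wave equation*, Camb. J. Math. 1 (2013).
- [DL] B. Dodson, A. Lawrie, *Scattering for the radial 3D cubic wave equation*, Anal. PDE 8 (2015).
- [DN] T. Duyckaerts, G. Negro, *Global solutions with asymptotic self-similar behaviour for the cubic wave equation*, arXiv:2304.09567.
- [DR] M. Dafermos, I. Rodnianski, *A new physical-space approach to decay for the wave equation with applications to black hole spacetimes*, XVIth International Congress on Mathematical Physics (2010).
- [DS] R. Donninger, B. Schörkhuber, *Stable self-similar blow up for energy subcritical wave equations*, Dyn. Partial Differ. Equ. 9 (2012).
- [DZ] R. Donninger, A. Zenginoğlu, *Nondispersive decay for the cubic wave equation*, Anal. PDE 7 (2014).
- [FM] P. Feehan, M. Maridakis, *Łojasiewicz–Simon gradient inequalities for analytic and Morse–Bott functions on Banach spaces*, J. Reine Angew. Math. 765 (2020).
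- [JKL] E. Jeong, Y. Kwon, S. Lee, *Uniform Sobolev inequalities for second order non-elliptic differential operators*, Adv. Math. 302 (2016).
- [JL] J. Jendrej, A. Lawrie, *Soliton resolution for the energy-critical nonlinear wave equation in the radial case*, Ann. PDE 9 (2023).
- [KRS] C. Kenig, A. Ruiz, C. Sogge, *Uniform Sobolev inequalities and unique continuation for second order constant coefficient differential operators*, Duke Math. J. 55 (1987).
- [KSV] R. Killip, B. Stovall, M. Vişan, *Blowup behaviour for the nonlinear Klein–Gordon equation*, Math. Ann. 358 (2014).
- [MZ1] F. Merle, H. Zaag, *Determination of the blow-up rate for a critical semilinear wave equation*, Math. Ann. 331 (2005).
- [MZ2] F. Merle, H. Zaag, *On growth rate near the blowup surface for semilinear wave equations*, Int. Math. Res. Not. (2005).
- [Si] L. Simon, *Asymptotics for a class of non-linear evolution equations, with applications to geometric problems*, Ann. of Math. 118 (1983).
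- [SS] R. Shen, G. Staffilani, *A semi-linear shifted wave equation on the hyperbolic spaces with application on a quintic wave equation on $\mathbb R^2$*, Trans. Amer. Math. Soc. 368 (2016).
- [Tao] T. Tao, *A (concentration-)compact attractor for high-dimensional non-linear Schrödinger equations*, Dyn. Partial Differ. Equ. 4 (2007).
- [Tat] D. Tataru, *Strichartz estimates in the hyperbolic space and global existence for the semilinear wave equation*, Trans. Amer. Math. Soc. 353 (2001).
- [Tr] N. Trudinger, *Remarks concerning the conformal deformation of Riemannian structures on compact manifolds*, Ann. Scuola Norm. Sup. Pisa 22 (1968).
- [Z] H. Zaag, *Soliton resolution at blow-up for the subconformal nonlinear wave equation*, arXiv:2609.17245.
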